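# SNARKS HAVE BOUNDED CYCLIC CONNECTIVITY

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

We prove that there is an integer $k$ such that every cyclically $k$-connected cubic graph is 3-edge-colorable. Jaeger and Swart conjectured in 1980 that this holds with $k=7$. Our value of $k$ is very large, and the value seven remains open. The theorem implies that every vertex-transitive cubic graph of sufficiently large girth is 3-edge-colorable.

## 1. INTRODUCTION

Robertson, Seymour and Thomas [18] studied cyclically 5-connected cubic graphs in order to attack Tutte's conjecture that every 2-edge-connected cubic graph with no 3-edge-coloring topologically contains the Petersen graph. The last step of that program was recently supplied in [12]. Tutte's conjecture says nothing about cubic graphs of higher cyclic connectivity, because they all contain the Petersen graph. For those graphs there is the following conjecture of Jaeger and Swart [13].

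**(1.1) Conjecture.** *Every cyclically 7-connected cubic graph is 3-edge-colorable.*

To our knowledge, (1.1) was not known with any constant in place of seven. Our main result provides one.

**(1.2)** *There exists an integer $k$ such that every cyclically $k$-connected cubic graph is 3-edge-colorable.*

Cyclic connectivity cannot be replaced by girth, because Kochol [15] constructed cyclically 5-connected snarks of arbitrarily large girth. Related positive results concern random cubic graphs [19] and regular expanders of large degree [5].

The cyclic connectivity of a connected vertex-transitive cubic graph equals its girth [16]. We therefore obtain the following, which proves for large girth the conjecture [3] that cubic Cayley graphs are 3-edge-colorable.

**(1.3)** *Every vertex-transitive cubic graph of sufficiently large girth is 3-edge-colorable.*

It also follows from (1.2) that the 5-flow, Berge–Fulkerson and 5-cycle double cover conjectures hold for cubic graphs of sufficiently large cyclic connectivity.

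The proof uses absorption, in the spirit of [20]. We set aside a sparse bipartite subgraph $H$, equipped with *terminal edges*. A coloring of the rest of $G$ that is balanced on the terminal edges can be converted into a coloring of $G$. When terminal edges are counted as boundary, the rest of $G$ satisfies a linear isoperimetric inequality, and this enables us to color it. We then achieve balance by four rounds of Kempe changes, from which $H$ is protected by four layers of paths.

Three further ideas are borrowed. Splitting along overloaded cuts is modeled on Benczúr and Karger [4]. The balancing is related to Hilton's evenly equitable colorings [11]. Applying the local lemma to a random matching of the kind studied in [10] is due to Kahn [14].

We use the following terminology. For $A\subseteq V(G)$, $\delta A$ is the set of edges with exactly one end in $A$, and $G|A$ is the subgraph induced by $A$. As in [18], a cubic graph is *cyclically $k$-connected* if it is 3-connected, has at least $2k$ vertices, and every edge-cut of size less than $k$ has a side with no circuit. Such a graph has girth at least $k$ and satisfies
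$$|\delta A|\ge\min\{k,\ |A|,\ |V(G)-A|\}.$$
An *arc* is an edge with a direction. Throughout, $G$ is a cyclically $k$-connected cubic graph. All constants are independent of $G$, and $k$ is chosen last. Thus every ball of constant radius is a tree.

Section 2 lists the results we quote. We construct $H$ in Sections 3 and 4, and in Section 5 we show which colorings it absorbs. Sections 6, 7 and 8 construct such a coloring, and Section 9 completes the proof.

## 2. TOOLS

We use without comment the max-flow min-cut theorem, Petersen's 2-factor theorem, Cheeger's inequality, and the Chernoff and bounded differences inequalities. The local lemma is used in the following form [2].

**(2.1)** *Let $A_i$ be finitely many events with an adjacency relation, and let $0\le x_i<1$. Suppose that each $A_i$, conditioned on the failure of any set of events not adjacent to it, has probability at most $x_i\prod_{j\sim i}(1-x_j)$. Then with positive probability no $A_i$ occurs.*

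The next result is due to Haxell [9].

**(2.2)** *Let the vertices of a graph be partitioned into classes. Suppose there is no nonempty set $A$ of classes for which some set of at most $2|A|$ vertices contains a neighbor of every vertex of those classes. Then some stable set meets every class. This applies in particular if the size of every class exceeds twice the maximum degree.*

**(2.3)** *For all $m,\Delta\ge1$ there exists $\nu$ with the following property. If each edge of a $\nu$-connected simple graph conflicts with at most $\Delta$ others, then the graph has an $m$-connected spanning subgraph with no two conflicting edges.*

*Proof.* By [8], a $20\Delta m(m+1)$-connected graph has $2\Delta$ edge-disjoint spanning $m$-rigid subgraphs. By [1], a matroid with $2\Delta$ disjoint bases has a base that is stable in any given graph of maximum degree $\Delta$. Apply this to the rigidity matroid, and use the fact that $m$-rigid graphs on more than $m$ vertices are $m$-connected. ∎

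The last two results are from [6] and [21], respectively.

**(2.4)** *Let $T$ be a set of vertices of a multigraph, and let every edge-cut separating $T$ have size at least $6m+6$. Then there are edge-disjoint paths with ends in $T$ and interiors outside $T$ which, regarded as edges, form $m$ edge-disjoint spanning trees on $T$.*

**(2.5)** *A 36-edge-connected multigraph has an orientation with prescribed outdegrees modulo four at all vertices but one.*

## 3. A RANDOM SCAFFOLD

Let $\tilde G$ be the bipartite double cover of $G$; its vertices have *signs* $\pm1$. Let $\Lambda=10^5$ and $p=2^{-r}$, where $r$ is a large constant. We construct subgraphs $S_0\subseteq S_1\subseteq\dots\subseteq S_{200}$ of $\tilde G$. Each consists of disjoint trees, called *objects*, and edges attaching objects to one another. *Object distance* is distance after every object is contracted. An *end* of $S_i$ is an arc that has its tail in $S_i$ and is not an edge of $S_i$.

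Stage $i$ has parameters $T,D,\gamma,\theta$ and an odd integer $r_i>\Lambda$. We write $T_0$ for the value of $T$ at stage 0. Stage 0 has one *type*. Stages 1, 2 and 3 have $D$ types of *phase* $+$ and $D$ types of phase $-$. Later stages have $D$ types, all of phase $+$. The objects are as follows.

- **Combs.** A comb is a path of a fixed even order with $T$ specified arcs leaving it, its *teeth*. The teeth are at distance at least $\Lambda$ from each other and from the endvertices. For each type we choose every comb in $\tilde G$ independently, so that on average $\gamma p$ of them start at each vertex.

  A *landing* of type $\tau$ from an arc $e$ is a path of length $r_i$ that starts with $e$ and finishes with a reversed tooth of a chosen comb of type $\tau$, its *target*. Let $N$ be the expected number of landings. To *land* from $e$ is to choose one uniformly at random. If there are fewer than $N/2$, the attempt *fails* and its target is a symbol $*$. This has probability at most $4/N$.

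- **Wires.** For each type we choose every path of length three independently with probability $p$, and land from its two outer edges, directed outward. The middle edge and the interiors of the two landings form a wire.

- **Sockets** (stage 0 only). A socket consists of two isomorphic halves. A half has a path $w\,t\,u$, a neighbor $v_1$ of $t$, and neighbors $v_2,v_3$ of $u$. Each $v_j$ is the root of a complete binary tree on seven vertices. The trees at $v_1,v_2$ have phase $+$, and the tree at $v_3$ has phase $-$. The two vertices $w$ are adjacent and are called *entries*. To the first vertex of every comb we attach a uniformly embedded socket, by an edge to one of its entries.

- **Trunks and leads** (stages $i\ge1$). Fix a subcubic tree of depth $O(\log D)$ that has a perfect matching, a leaf called its *root*, and $D$ teeth. Its leaves, branch vertices and teeth are to be pairwise at distance at least $\Lambda$. For every end $e$ of $S_{i-1}$ we embed this tree uniformly beyond $e$, with its root at the head of $e$. This is the trunk of $e$, and it has the phase of $e$. Its teeth correspond to the $D$ types of that phase, and we land from each tooth with its type. The interiors of these landings are leads.

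An end of $S_0$, $S_1$ or $S_2$ has phase $-$ if its tail lies in a socket tree or object of phase $-$. All other ends have phase $+$.

We finish stage $i$ by some deletions. First delete the leads and wires that failed or that share a tooth of a comb. Regard what remains as an abstract graph in which distinct objects are disjoint. Its natural map to $G$ is locally injective. An *accident* is a pair of vertices whose images have distance at most $\Lambda$ and less than their distance in the abstract graph. Delete each object of stage $i$ involved in an accident, and then each lead, wire or socket attached to a deleted comb or trunk. The result is $S_i$.

A path of length at most $\Lambda$ between surviving vertices cannot pass through a deleted object. Hence we have the following.

**(3.1)** *If the images in $G$ of two vertices of $S_i$ have distance $j\le\Lambda$, then the two vertices are joined in $S_i$ by a path of length $j$.*

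A *pair of stage $i$* consists of two ends of $S_{i-1}$, possibly equal, that have the same phase and object distance at most $\Lambda$. We make the following definitions for $i=200,199,\dots,0$ in turn.

An object of stage $i$ is *dead* if, for some $j>i$, it has object distance at most $\Lambda$ in $S_{j-1}$ from a member of a bad pair of stage $j$. It is *usable* if it belongs to $S_i$ and is not dead. For a lead or wire we also require its combs and trunk to be usable. For a wire of stage 0 we require in addition that the sockets of its combs be usable.

Let $i\ge1$. For each type $\tau$ choose a partition $\pi_\tau$ of the usable combs of that type so as to minimize
$$\#\{\text{usable wires joining different parts}\}-\theta\,\#\{\text{pairs whose leads of type }\tau\text{ are usable and reach different parts}\}.$$
A pair is *joined in $\tau$* if its leads of type $\tau$ are usable and reach the same part. It is *good* if it is joined in at least $(1-\eta)D$ types, where $\eta=10^{-5}/T_0$. Otherwise it is *bad*. We shall have $\theta\le1$ and $D\ge 10^5TT_0/\theta$.

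**(3.2)** *For some good pairs of stage $i$, let an amount be specified that is to be sent from one member to the other. Suppose that the amounts involving any one end total at most $10T_0$, and let $q(e)$ be the net amount leaving the end $e$. Then there is a flow that enters along each end $e$ with value $q(e)$ and has absolute value at most $\max|q|+10^{-3}$ on every edge. It uses only the trunks of the ends involved, their usable leads, and usable combs and wires of stage $i$. If the pairs are disjoint and all amounts equal one, the bound can be replaced by one.*

*Proof.* Divide each amount equally among the types in which its pair is joined. The uniform distribution on those types is within $\eta$ of the uniform distribution on all $D$ types. This gives both bounds on trunks and leads.

By the choice of $\pi_\tau$, if a part is split in two, then the number of usable wires across the split is at least $\theta$ times the number of pairs across it. So the amounts assigned to $\tau$ can be routed with at most $20T_0/(D\theta)$ on each wire and lead. Each edge of a comb then carries at most $20TT_0/(D\theta)\le10^{-3}$. ∎

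A usable wire of stage 0 is called a *tie* between its two sockets. A *cluster* is a component of the graph of usable sockets and ties that contains a circuit. Sockets in clusters are *active*. Since $G$ has girth at least $k$, every cluster has $\Omega(k)$ sockets.

**(3.3)** *There are a choice of parameters and a constant $\varepsilon_0>0$ such that some outcome has the following property. For every $Z\subseteq V(G)$, the sum of $|\delta Z|$ and the number of active sockets with image in $Z$ is at least $\varepsilon_0|Z|$.*

*Proof.* Call $Z$ *dense* if $G|Z$ is connected and $|\delta Z|\le\varepsilon_0|Z|$. It suffices to treat dense sets. We choose $\varepsilon_0$ after the parameters. Hence terms bounded by a constant times $|\delta Z|$ are negligible, and we omit them. In particular it is immaterial which vertex of an object or pair is used to decide whether it is "in $Z$".

A quantity is *polynomial* if it is at most a fixed power of $r$. All of $T,D,r_i,1/\gamma,1/\theta$ will be polynomial. The construction of $S_i$ uses independent random variables located at the vertices of $G$, has polynomial range, and commutes with local isomorphisms.

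Fix a stage $i$. Let $m$ be a polynomial bound, depending only on the earlier stages, for the following:

- the range and the parameters of those stages;
- the number of pairs containing a given end;
- the distance between the members of a pair;
- the number of objects that a bad pair makes dead;
- $1/p$ times the expected number of pairs at a vertex.

For $i=0$ let $m=1$.

(1) *For each type, the expected number of deleted leads and wires per vertex is at most*
$$p\left(O\!\left(\frac{m^2}{\gamma T}\right)+\mathrm{poly}(r)\,p+\frac{2^{O(m+r)}}{N}\right).$$
*At stage 0 this remains true if we include wires whose combs lose their sockets.*

The last term accounts for failures. Given the combs, a specified landing is chosen with probability at most $2/N$, and $N=\Theta(\gamma Tp2^{r_i})$. The arcs from which we land have density $O(mp)$, and they occur independently at distances beyond $O(m+r)$. Summing over two landings at a common tooth gives the first term, and a contribution to the last.

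It remains to count accidents. Every object descends from a comb or wire through a bounded sequence of objects. Call this sequence, together with the targets of its landings, the *pedigree* of the object. Two objects whose pedigrees meet are joined in the abstract graph by a path of polynomial length. By local injectivity and girth, they have no accident.

The probability of a specified embedded pedigree is at most the product of the probabilities of its steps, where a landing counts as $2/N$ times the probability that its target is chosen. For two disjoint pedigrees these bounds multiply. Summed over all pedigrees whose last object contains a given vertex, the bound is $\mathrm{poly}(r)\,p$, by symmetry. So the expected number of accidents per vertex is $\mathrm{poly}(r)\,p^2$. This proves (1).

Now let $i\ge1$, and fix a type and a dense set $Z$. Let $\pi$ be a partition of the set consisting of $*$ and all chosen combs of this type. Before any deletions, let $R(\pi)$ be the number of pairs in $Z$ whose two targets lie in different parts. Let $W(\pi)$ be the corresponding number of wires.

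(2) *There is a polynomial $\kappa\ge m$, depending only on the earlier stages, such that*
$$\mathbb E\max_\pi\,\bigl(R(\pi)-\kappa W(\pi)\bigr)\le O(\kappa\gamma)\,p|Z|+2^{O(m+r)}N^{-1/8}|Z|.$$

Merging the parts at random into two classes halves both counts in expectation. So it suffices to consider partitions into a set $Y$ of combs and its complement. Condition on the combs. Let $n$ be the number of them within reach of $Z$, so that $\mathbb En=O(\gamma p|Z|)$. Let $f(e)$ be the probability that landing from $e$ gives a target in $Y$, and let
$$d_f(e,e')=f(e)(1-f(e'))+f(e')(1-f(e)).$$
This function satisfies the triangle inequality.

Let $\Phi(f)$ be the sum of $d_f$ over the two outer arcs of all paths of length three in $Z$. Let $\Psi(f)$ be the sum, over the pairs in $Z$, of $d_f$ at the relevant teeth of their two trunks.

A sum $X$ of independent indicators with mean $\mu$ satisfies $\mathbb Ee^{\mu/2-X}\le1$ and $\mathbb Ee^{X-2\mu}\le1$. There are $2^n$ sets $Y$, and the pairs can be split into $2m$ families of disjoint pairs. Hence
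$$\mathbb E\max_Y\,\bigl(p\Phi(f)/2-W\bigr)\le n,\qquad \mathbb E\max_Y\,\bigl(R-2\Psi(f)\bigr)\le 2mn.$$

Next we replace $\Psi$ by its expectation $\bar\Psi$ over the earlier stages and the trunks, which are independent of the combs. Sample each member of $Y$ with probability $N^{-1/2}$. Let $f'(e)$ be $N^{1/2}$ times the probability of landing from $e$ in the sample, truncated at one. Distinct landings from $e$ have distinct targets, so $\mathbb E|f'(e)-f(e)|=O(N^{-1/4})$.

Thus some sample of size at most $3nN^{-1/2}$ approximates $f$ within $O(N^{-1/4})$ on average over the relevant arcs. Replacing $f$ by $f'$ changes $\Psi$ and $\bar\Psi$ by at most $2^{O(m+r)}N^{-1/4}|Z|$. There are at most $\exp(nN^{-1/4})$ such functions $f'$. For each of them, $\Psi(f')$ is subgaussian with variance parameter $2^{O(m+r)}|Z|$, by bounded differences. Therefore
$$\mathbb E\max_Y\,\bigl(\Psi(f)-\bar\Psi(f)\bigr)\le 2^{O(m+r)}N^{-1/8}|Z|.$$

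Finally, any two arcs with a common tail are both opposite to one common arc in paths of length three. So, by the triangle inequality, $d_f(e,e')$ is at most an absolute constant times the sum of those terms of $\Phi$ whose middle edge meets the path between the tails of $e$ and $e'$. For a term of $\Psi$ that path has length $O(m+r)$. By symmetry, the expected number of these paths through a vertex is $O(m(m+r))\,p$. Hence $\bar\Psi(f)\le\kappa p\Phi(f)/4$ for a suitable $\kappa$. Combining the four inequalities proves (2).

We now choose the parameters, stage by stage. At stage 0 let $\gamma=\zeta_0=1$, let $T_0$ be a large absolute constant, and let $r_0$ be a large polynomial. At stage $i\ge1$ put
$$\eta_i=\min_{j<i}\zeta_j/(400m^2).$$
Choose $\zeta_i,\theta,\gamma$ much smaller than $\eta\eta_i/(\kappa m)$. Then choose $T$, $D$ and $r_i$ large, in this order. For large $r$, the bound in (1) is then at most $\zeta_ip/100$, and the bound in (2) is at most $\eta\eta_ip|Z|/100$.

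For each dense $Z$, consider the quantities in (1) and (2), and the numbers of pairs, chosen combs and attempted wires in $Z$. Each has bounded differences and depends on $O(|Z|)$ variables. So there is a constant $\beta>0$, independent of $\varepsilon_0$, such that with probability at least $1-e^{-\beta|Z|}$ all of them are within a negligible multiple of $|Z|$ of their means.

Every dense set has at least $k$ vertices. A dense set of size $z$ containing a given vertex is determined by an exploration of at most $3z$ edges, at most $\varepsilon_0z$ of which are boundary edges. Hence there are at most $e^{\sqrt{\varepsilon_0}\,z}$ such sets. For small $\varepsilon_0$, (2.1) applies with weights $e^{-\beta|Z|/2}$. We fix an outcome in which all these estimates hold.

(3) *In every dense $Z$, at most $\zeta_ip|Z|$ attempted leads and wires of each type of stage $i$ are not usable. If $i\ge1$, at most $\eta_ip|Z|$ pairs of stage $i$ are bad.*

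We use downward induction on $i$. The first assertion follows from (1) and the choice of $\eta_j$ for $j>i$.

For the second, compare $\pi_\tau$ with the partition obtained from it by making the usable combs in $Z$ into one new part. This shows that at most $3\theta mp|Z|$ usable wires in $Z$ join different parts of $\pi_\tau$. Extending $\pi_\tau$ by singletons, we obtain $W(\pi_\tau)\le(3\theta m+\zeta_i)p|Z|$. By (2), the number of pairs in $Z$ not joined in $\tau$ is at most
$$R(\pi_\tau)+m\zeta_ip|Z|\le\eta\eta_ip|Z|/2.$$
Summing over the at most $2D$ types proves (3).

At stage 0 about $12p|Z|$ wires are attempted in $Z$, and about $2p|Z|$ combs are chosen. So $Z$ contains at least $10p|Z|$ ties and at most $3p|Z|$ sockets. At least $7p|Z|$ of those ties lie in components with a circuit. Hence $Z$ contains at least $p|Z|/T_0\ge\varepsilon_0|Z|$ active sockets. ∎

## 4. THE ABSORBER

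Fix an outcome as in (3.3). By (3.1) we may identify $S_{200}$ with an induced bipartite subgraph of $G$. We write $s(v)$ for the sign of its vertex $v$. We shall repeatedly use the following consequence of the definitions: two ends of $S_{i-1}$ of the same phase form a good pair if both are within object distance $\Lambda/2$ of a usable object of $S_{i-1}$.

Except in sockets, no two vertices of stage $j$ that have degree three in $S_j$ are adjacent. So after entering an object of stage $j$ we can reach an end of $S_j$ within ten steps, without changing stage. Consequently every arc with its tail in $S_i$ starts a path of length at most $10(i+2)$ whose last arc is an end of $S_i$, and along which the stage does not decrease after the first arc. We call this an *escape path*.

The edges $wt$ of active sockets are the *terminal edges*. Escape paths through entries are chosen so as not to turn into a terminal edge. Let $L_0$ consist of the vertices $t,u$ of the active sockets. Let $L_1$ be the vertex-set of the following:

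- the six trees of each active socket;
- the trunks at the ends of those trees, and their usable leads;
- all usable combs and wires of stage 1.

Once $L_j$ is defined, a *pendant edge* of $L_j$ is an edge from $L_j$ to a vertex outside $L_0\cup\dots\cup L_j$.

**(4.1)** *There are further disjoint sets $L_2,\dots,L_7$, with $L_j\subseteq V(S_j)$, such that the following hold for $1\le j\le6$.*

(i) *$L_{j+1}$ consists of the interiors of internally disjoint paths of odd length greater than one, called legs. Their end-edges are the pendant edges of $L_j$, each used once.*

(ii) *If $j\le2$, the two endvertices of each leg have the same phase. We give that phase to the leg.*

(iii) *The union of $L_0,\dots,L_{j+1}$ and the active entries contains every path of length at most $10^4$ between two of its vertices.*

*Proof.* We first pair the pendant edges of $L_j$ so that paired edges leave $L_j$ at vertices of opposite signs, and of equal phases if $j\le2$. For $j\ge2$ we pair the pendant edges at consecutive vertices of each leg.

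Let $j=1$. Every object of stage 1 has a perfect matching. So the arcs leaving it can be matched in such a way that matched arcs have tails of opposite signs. We arrange that the attaching arcs of a lead or wire, and the arc attaching the root of a trunk, are matched to pendant arcs that are not teeth. In a socket we match each end of a tree with its mirror image. Following matchings and attachments alternately now pairs the pendant edges of $L_1$. Each such chain meets at most three objects.

Extend each pendant edge of $L_j$ to an escape path to an end of $S_j$. These paths are disjoint, by (iii) for the preceding layers. Paired edges give good pairs. By (3.2) and the integrality of flows, the ends reached from positive vertices can be linked to the ends reached from negative vertices by edge-disjoint paths in usable objects of stage $j+1$. Since $G$ is cubic, these paths are vertex-disjoint. Together with the escape paths they form legs satisfying (i) and (ii).

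It remains to check (iii); the argument also covers the initial case $j=0$. The branch vertices and teeth divide each stage other than 0 into *segments*, which are paths of length at least $\Lambda$. Our set consists of whole sockets, whole segments, and escape paths, each of which starts at a vertex already in the set. So it meets a segment either entirely, or in subpaths of length at most 500 containing endvertices of the segment. Moreover, if it contains the root of a trunk, it contains the vertex to which that root is attached.

By (3.1), a path as in (iii) lies in $S_{j+1}$, and it contains no whole segment. So it descends through roots, runs through one socket or at most two segments, and then ascends through roots. By the previous paragraph each of these portions lies in the set. ∎

Let $H=L_0\cup\dots\cup L_3$ and $K=L_0\cup\dots\cup L_7$. Then $\delta K$ consists of the terminal edges and the pendant edges of $L_7$. Every vertex of $K$ is within distance 500 of a usable object of $S_7$. So at all later stages the ends near $K$ keep their trunks, and $S_{199}$ contains every vertex within distance 192 of $K$.

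Let $X_m$ be the set of vertices at distance greater than $m$ from $K$ after the terminal edges are deleted. Thus $X_0=V(G)-K$, and the active entries belong to $X_{100}$.

**(4.2)** *There are values $x(e)\ge0$ on the edges incident with $X_0$ that sum to one at each vertex of $X_0$ and satisfy the following. The pendant edges of $L_7$ have value one. The edges of $G|X_1$ have values in $[1/4,1/2]$. The edges incident with $X_{15}$ have values within $1/500$ of $1/3$.*

*Proof.* Start with $1/3$ everywhere. A flow in $S_{200}$, measured from positive to negative vertices, can be added to $x$ without changing the sum at any vertex where it is conserved.

Add $2/3$ to each pendant edge of $L_7$. For $1\le j\le10$, add $(2/3)(-1/2)^j$ to the $2^j$ edges that lie $j$ steps beyond it. Continue each of the last amounts along an escape path to an end of $S_{199}$. Consecutive vertices of a leg have opposite signs, so these amounts cancel in disjoint good pairs. Now apply (3.2). ∎

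**(4.3)** *There is a constant $\varepsilon>0$ with the following property. Let $1\le m\le100$ and $Y\subseteq X_m$, and let $\partial Y$ be the number of edges between $Y$ and $X_m-Y$. Then*

(i) *$\partial Y\ge\varepsilon\min\{k,|Y|,|X_m-Y|\}$, and*

(ii) *the sum of $\partial Y$ and the number of terminal edges incident with $Y$ is at least $\varepsilon|Y|$.*

*Proof.* The objects of stage 200 lie in $X_m$. Call a good pair of stage 200 *split* if exactly one of its two heads is in $Y$. Applying (3.2) to a maximal family of disjoint split pairs shows that there are $O(\partial Y)$ split pairs.

For each $u\notin X_m$ choose an end $e_u$ of $S_{199}$ reached by an escape path from $u$. Let $Y'$ consist of $Y$ and those $u$ for which $e_u$ has its head in $Y$. We claim that $|\delta Y'|=O(\partial Y)$. Let $uv\in\delta Y'$ with $u\notin X_m$. If $v\notin X_m$, then $\{e_u,e_v\}$ is split. If $v\in X_m$, take an escape path starting with $uv$. By (4.1)(iii) it stays in $X_m$. Either it contains an edge between $Y$ and $X_m-Y$, or its last arc forms a split pair with $e_u$. Each edge and each pair is used a bounded number of times, and the claim follows.

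Now (i) follows from the cyclic connectivity of $G$. An active socket contained in $Y'$ has its entries in $Y$, so (ii) follows from (3.3). ∎

## 5. KEMPE CHANGES

An *outer coloring* assigns colors $a,b,c$ to the edges with an end outside $H$. It must be proper at every vertex outside $H$, and must give color $a$ to the pendant edges of $L_3$. It is *standard* if the legs of $L_4$ and $L_6$ are colored $a,b,\dots,b,a$, the legs of $L_5$ and $L_7$ are colored $c,b,\dots,b,c$, and the pendant edges of $L_7$ are colored $a$.

We regard each active socket as a new vertex, called a *hub*, incident with its two terminal edges. The incidence with $wt$ has sign $s(t)$. Choose a spanning tree of each cluster, and replace each of its ties by eight *virtual edges* between the two hubs. Four have sign $+$ at the first hub and $-$ at the second, and four have the reverse signs.

Suppose that the virtual edges are also colored, in any way. The *flux* of a color at a hub is the sum of the signs of the incidences of that color. We denote the three fluxes by $a,b,c$. They satisfy $a+b+c=0$. An *$xy$-chain* is a path between hubs whose colors alternate between $x$ and $y$, or a virtual edge of one of those colors. Its two hubs may coincide.

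**(5.1)** *If an outer coloring and a coloring of the virtual edges have $a=0$ and $b$ even at every hub, then $G$ is 3-edge-colorable.*

*Proof.* The $bc$-chains form a multigraph on the hubs with all degrees even. Call a chain *mixed* if its end-edges have different colors. Each component has an even number of mixed chains, because $b$ is even. Following Euler tours, we can therefore give labels $\sigma=\pm1$ to the incidences of colors $b$ and $c$ so that:

- the labels at each hub sum to zero;
- the two labels of a chain are equal exactly when it is mixed.

The *phase* of such an incidence is its label times its sign. At each hub both the labels and the signs of these incidences sum to zero. Hence the signs in each phase sum to zero. The two incidences of a virtual edge have the same phase.

We construct a perfect matching $M$ of $G$. It contains all edges of color $a$. In each half of an active socket it also contains:

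- $uv_3$, if $wt$ has color $a$;
- $tv_1$ and $uv_3$, if $wt$ has phase $+$;
- $tv_1$ and $uv_2$, if $wt$ has phase $-$.

It remains to match the rest of $L_1\cup L_2$. Give the value $1/3$ to all edges incident with $L_1$, and the values $1/3,2/3,\dots,1/3$ along the legs of $L_2$. Now change the values of $tv_1,uv_2,uv_3$ to zero or one, as prescribed above. This injects flow into the socket trees. We divide it equally at each branching, so that each end receives at most $1/12$ in absolute value.

A half with $s(t)=s$ injects $s\cdot[wt\text{ has phase }+]$ into its trees of phase $+$. It injects $s\cdot[wt\text{ has phase }-]-2s/3$ into its tree of phase $-$. The terms $2s/3$ cancel between the two halves. So in each phase, the net injection at a socket is cancelled by sending one unit along each virtual edge of that phase.

Choose one representative end in each phase of each socket, and send all amounts through the representatives. These transfers use good pairs of stage 1, and (3.2) routes them within $L_1$ with less than $1/3$ on each edge. We obtain a fractional perfect matching of the uncovered part of the bipartite graph $G|(L_1\cup L_2)$. Hence there is an integral one, which completes $M$.

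Label a vertex $v$ of $L_1\cup L_2\cup L_3$ by $s(v)$ times its phase. Label $t$ and $u$ likewise, using the phase of $wt$, or $+$ if $wt$ has color $a$. Every edge of $G|H$ outside $M$ joins opposite labels. By the choice of $\sigma$, the labeling extends along the $bc$-chains. The other circuits of $G\backslash M$ alternate between $b$ and $c$. So $G\backslash M$ is bipartite, and $G$ is 3-edge-colorable. ∎

The *$a$-flux of a cluster* is the sum of the signs of its terminal edges of color $a$.

**(5.2)** *Suppose there is a standard outer coloring in which every cluster, with at most one exception, has $a$-flux divisible by four and an even number of terminal edges of color $b$. Then $G$ is 3-edge-colorable.*

*Proof.* The eight virtual edges of a tie can supply any value of $a$ modulo four together with any value of $b$ modulo two. Working inward from the leaves of the spanning trees, we color them so that $4\mid a$ and $2\mid b$ at every hub except one hub $\omega$.

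Both $|V(G)-H|$ and the number of pendant edges of $L_3$ are even. So the total numbers of terminal edges of colors $a$ and $b$ are even. Hence $a,b,c$ are even at $\omega$ as well.

We interchange colors on chains in four rounds, using the pairs $bc$, $ab$, $bc$, $ab$ in this order. In round $j$ let $U_j=L_4\cup\dots\cup L_{8-j}$. By induction, the edges from $U_j$ to $V(G)-H-U_j$ all have the color not used in that round. So no chain from a hub enters $U_j$, and no edge incident with $U_j$ changes color. Therefore every chain that starts at a hub ends at a hub, and we retain an outer coloring throughout.

In a round with colors $x,y$, each incidence of those colors contributes $\pm1$ to $x-y$. At each hub, splice chains in pairs with opposite contributions for as long as possible, and ignore the closed trails that result. We obtain a multigraph $J$ with degrees $|x-y|$. Interchanging colors on a subgraph of $J$ moves $x$ in the direction of $y$ by the degree in that subgraph.

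Suppose that all degrees of $J$ except that of $\omega$ are divisible by $2m$. Add fewer than $m$ loops at $\omega$, and split all vertices into vertices of degree $2m$. By Petersen's theorem, for each $l\le m$ there is a subgraph of $J$ with all degrees even that takes the fraction $l/m$ of the degree at every hub other than $\omega$.

In the first three rounds we take the fractions $1/2$, $2/3$ and $1/2$. At a hub other than $\omega$ with $a=4j$, the fluxes become successively
$$(4j,-2j,-2j),\qquad(0,2j,-2j),\qquad(0,0,0).$$
At $\omega$ the fluxes remain even, and after the third round $|b-c|\le2$. Hence $ab\le0$ there. In the fourth round $J$ consists of $|a-b|/2\ge|a|/2$ loops at $\omega$. Interchanging colors on $|a|/2$ of them makes $a=0$. Now (5.1) applies. ∎

## 6. SEPARATED WALKS

Let $X\subseteq V(G)$, and let $E$ be a set of edges incident with $X$. Members of $E$ with only one end in $X$ are *exits*. We say that $(X,E)$ is *$\varepsilon$-open* if $|E\cap\delta Y|\ge\varepsilon|Y|$ for all $Y\subseteq X$.

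A *walk* on $(X,E)$ consists of a set of arcs incident with $X$, called *states*, and a nonnegative matrix $P$ indexed by them. A state is *final* if its row is zero, and *initial* if its column is zero. We require the following.

(i) $P(e,f)=0$ unless $f$ continues $e$ without reversing it. Nonzero entries are at least $1/10$, and each row sums to zero or one.

(ii) There is a vector $\pi$ with entries in $[1/10,1]$ such that $\pi P\le\pi$.

(iii) States along exits are final or initial.

(iv) For $v\in X$, form a graph on the states incident with $v$ by joining two if there is a transition between them at $v$. Each component of this graph contains a final or initial state, or contains a state along every edge of $E$ at $v$.

**(6.1)** *For every $\varepsilon>0$ there exists $\lambda<1$ such that every walk on an $\varepsilon$-open pair satisfies $\|P^j\|\le7\lambda^j$ for all $j$.*

*Proof.* Let $S$ be a set of states, and let $Y$ be the set of vertices of $X$ incident with $S$. Consider the end in $Y$ of an edge of $E\cap\delta Y$. At that vertex, either $S$ contains a final or initial state, or there is a transition between $S$ and its complement. Hence
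$$\pi(S)-\sum_{e,f\in S}\pi(e)P(e,f)=\Omega(\varepsilon|S|).$$
Apply Cheeger's inequality to the symmetric part of $P$ in $\ell^2(\pi)$. Since $P$ is nonnegative, its numerical radius is at most some $\lambda<1$. By the power inequality [17], $P^j$ has numerical radius at most $\lambda^j$. So its norm in $\ell^2(\pi)$ is at most $2\lambda^j$, and the result follows. ∎

A family of disjoint paths is *$d$-separated* if any two of their vertices at distance at most $d$ in $G$ are joined by a subpath of that length of one of them.

**(6.2)** *For all $\varepsilon,d$ there exists $d'$ with the following property. Given a walk on an $\varepsilon$-open pair, let $U$ be a set of states pairwise at distance at least $d'$. Then there is a $d$-separated family of trajectories, one starting at each member of $U$, all ending at final states.*

*Proof.* Let $\lambda$ be as in (6.1). Choose $d_1,d_2,t,t'$ so that each is a large multiple of the preceding one, the factors depending only on $\lambda$. Let $d_1$ be large. Put $n=t+t'$, $q=4^{-d_2}$ and $d'=10n$.

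If the members of a set $C$ of states are pairwise at distance at least $l$, then
$$P^j(e,C)\quad\text{and}\quad\sum_{f\in C}P^j(f,e)\quad\text{are}\quad O\bigl(\lambda^{\min(j,\,l/3)}\bigr).\tag{1}$$
For $j\le l/3$ at most one member of $C$ contributes. For larger $j$ we use also that all row and column sums of powers of $P$ are at most ten.

Put each state in $C_0$ independently with probability $q$. Let $C$ consist of $U$ and those members of $C_0$ that have no other member of $C_0\cup U$ within distance $d_2$.

A *run* is a trajectory of one of two kinds. Either it has $n$ steps and ends in $C-U$, at its *head*, or it reaches a final state in fewer steps. Its *weight* is its probability, divided by $q$ in the first case. We can choose $C_0$ so that the following hold for every state $e$.

(2) *$P^t(e,C_0)\le2q$ and $\sum_{f\in C_0}P^t(f,e)\le20q$.*

(3) *The runs from $e$ that after step $t'$ stay farther than $d_2$ from all members of $C_0\cup U$, except their own head, have total weight at least $3/4$.*

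Indeed, (2) fails with probability $\exp(-\Omega(q\lambda^{-t}))$. The weight in (3) has expectation $1-O(t2^{d_2}q)-2^{O(t)}\lambda^{t'}$. One random choice affects it by at most $2^{O(t)}\lambda^{t'}$, and these effects sum to $2^{O(t)}$. So (3) fails with probability at most $\exp(-\lambda^{-t'/2})$. Each event depends on $2^{O(n)}$ others, and (2.1) applies.

A run from a member of $C$ is *clean* if no member of $C$, other than its start and head, is within distance $d_1$ of it. By (2), the continuations of a trajectory with at least $t$ steps to go have total weight at most three. So by (1) the runs from a given member of $C$ that violate cleanness in their first $t'$ steps have weight at most $n2^{O(d_1)}\lambda^{d_2/6}$. By (3), the clean runs from each member of $C$ have weight at least $1/2$.

Two clean runs with different starts *conflict* if they come within distance $d$ and neither starts at the head of the other. Let $A\subseteq C$, and let $B$ be a set of at most $2|A|$ clean runs. We bound the weight of the clean runs from $A$ that conflict with members of $B$.

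Those that share a head with a member of $B$ have weight at most $14\lambda^n|A|/q$, by (6.1). By cleanness, any other conflict occurs at least $d_1/2$ steps from the start and from the head. The total weight of runs that occupy a given state at a given such step is $O(\lambda^{d_1/2}+q)$. To see this when at least $t$ steps remain, apply (1) to the past and (2) to the future. Otherwise apply (2) to the past and (1) to the future; the set $U$ adds only $O(\lambda^t)$ to the bound in (2).

The conflicting weight is therefore at most
$$\bigl(14\lambda^n/q+O(n^22^d(\lambda^{d_1/2}+q))\bigr)|A|<|A|/2.$$
By (2.2) we can choose one clean run from each member of $C$, with no conflicts. Their heads are distinct and lie outside $U$. Concatenating runs, starting from $U$, gives the required trajectories. ∎

## 7. JOINING THE CLUSTERS

A *connector* is a path whose end-edges are terminal edges and whose interior lies in $X_{30}$. We regard it as an edge between the two corresponding clusters.

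**(7.1)** *For every constant $d\ge100$ there are connectors forming 73 edge-disjoint spanning trees on the set of clusters. Their interiors are 30-separated, and the union of their interiors meets every ball of radius $d$ in at most two subpaths.*

*Proof.* The set $X_{100}$, with its edges and the terminal edges, is $\varepsilon$-open by (4.3). Partition it into connected sets of large bounded size. By (2.2) we can choose a vertex in each, pairwise far apart in $G$. Apply (6.2) to the uniform non-backtracking walk, started at these vertices.

We obtain a $2d$-separated family of paths in $X_{100}$, called *rails*, each followed by a terminal edge. Every vertex of $X_{30}$ is within bounded distance of a rail in $G|X_{30}$. Fix a forest of shortest paths to the rails in that graph.

Each edge of $G|X_{30}$ that lies in neither the forest nor a rail determines a *link*, consisting of that edge and the forest paths from its ends. Each terminal edge that does not follow a rail determines a link in the same way. Two links *conflict* if they come within distance $2d$ in $G$. Each link conflicts with at most a constant number $\Delta$ of others. Let $\nu$ be given by (2.3) with $m=444$.

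Cut each rail into *pieces* of at most $8\nu$ vertices, all but the last having at least $4\nu$ vertices. The *region* of a piece is the set of vertices joined to it by the forest. Regions have bounded size.

Define a simple graph $Q$ as follows. Its nodes are the pieces, and the terminal edges that do not follow a rail. Its edges are the links and the edges between consecutive pieces. In addition, for each cluster we make a clique of the nodes representing its terminal edges, where a terminal edge following a rail is represented by the last piece of that rail.

(1) *$Q$ is $\nu$-connected.*

Suppose that a set $S$ of fewer than $\nu$ nodes separates $Q$ into sides $A$ and $B$. The union of the regions of $A$ has bounded boundary in $G|X_{30}$. By (4.3)(i) and symmetry, we may assume that this union has bounded size.

Suppose that $A$ meets the clique of a cluster. Then all but $\nu$ of that cluster's entries lie in regions of $A\cup S$. This is impossible, because clusters have $\Omega(k)$ sockets. So $A$ consists of pieces that are not last pieces. By the girth, each of them has more than $\nu$ neighbors in $Q$, and the edges of $Q$ incident with $A$ form a forest. That forest has more than $\nu$ leaves, all in $S$, a contradiction. This proves (1).

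By (2.3), $Q$ has a 444-connected spanning subgraph with no conflicting links. Let $\Sigma$ be the union of its links and the rails, with the terminal edges of each cluster attached to a single new vertex. By Menger's theorem any two of the new vertices are joined in $\Sigma$ by 444 edge-disjoint paths. Thus (2.4) gives the connectors. Their interiors are disjoint because $G$ is cubic.

A ball of radius $d$ meets at most one chosen link and one subpath of a rail, and contains at most one branch vertex of $\Sigma$. This gives the last assertion.

Suppose that a vertex of a link is within distance 30 of a rail. The connecting path lies in $X_{30}$, because rails lie in $X_{100}$. By the choice of the forest, the link reaches that same part of the rail within 30 steps. Hence any two vertices of the connector interiors at distance at most 30 are joined by a path of that length in $\Sigma$. If this path were not contained in one connector, it would contain two branch vertices of $\Sigma$, which is impossible. ∎

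## 8. A MATCHING THAT MEETS EVERY CIRCUIT

Take connectors as in (7.1), with $d$ large in terms of $\varepsilon$. We call those of one spanning tree *fixed*, and the others *switches*.

**(8.1)** *There is a matching $M$, consisting of edges incident with $X_0$ and covering $X_0$, with the following properties. It contains the pendant edges of $L_7$, contains no edge of a fixed connector, and alternates along every switch. Moreover, if $M'$ is obtained by taking the symmetric difference of $M$ with any set of switches, then $(G|X_0)\backslash M'$ has no circuit.*

*Proof.* We first modify the values $x$ of (4.2). Give the value zero to the edges of fixed connectors, one to the third edges at their interior vertices, and zero to the other edges adjacent to those third edges. Give the value $1/2$ to the edges of switches, and zero to the third edges at their interior vertices.

A vertex of $X_0$ is *free* if it lies on no switch and is incident with no edge of value one. Let $X$ be the set of free vertices. Let $E$ consist of the edges of $G|X$ and the terminal edges incident with $X$. Every free vertex is incident with at least two edges of $E$, and its remaining edge, if any, has value zero.

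(1) *The pair $(X,E)$ is $\varepsilon/4$-open. The values on $E$ can be chosen in $[1/5,2/3]$ so as to sum to one at every free vertex.*

Moving away from the connectors, correct the sum at each vertex by changing its two outward edges equally. Stop at distance twelve, where errors of at most $2^{-11}$ remain. The corrections do not overlap, because the connectors are 30-separated.

Let $B$ be either the set of vertices with an error, or the set of free vertices with a new edge of value zero. From each member of $B$ take a path in $E$ leading away from its connector, until it has $d/2$ vertices or uses an exit. By (7.1), every vertex and edge lies on at most two of these paths. Writing $h(Y)=|E\cap\delta Y|$, we obtain
$$|B\cap Y|\le2h(Y)+4|Y|/d\qquad(Y\subseteq X).$$
With (4.3)(ii) this gives $\varepsilon|Y|\le3h(Y)+4|Y|/d$. So $h(Y)\ge\varepsilon|Y|/4$ when $d\ge16/\varepsilon$, and then $|B\cap Y|\le3h(Y)$.

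The last inequality passes to the bipartite double cover, by applying it to the union and the intersection of the two sheets of a set. There the errors can be routed to the exits with at most $3\cdot2^{-11}$ on each edge. Averaging over the two lifts of each edge proves (1).

Define a walk $P$ whose states are the arcs incident with $X$. Suppose that $e$ and $f$ are consecutive states at a vertex of $X_0$ lying on no switch, and let $g$ be the third edge there. Put $P(e,f)=x(g)/(1-x(e))$. All other entries are zero. This is a walk on $(X,E)$ with $\pi=1-x$. So $\|P^j\|\le7\lambda^j$, where $\lambda<1$ depends only on $\varepsilon$.

We choose constants in the following order:

- $\alpha>0$ is small in terms of $\lambda$;
- $d\ge\max\{100/\alpha,16/\varepsilon\}$;
- $d'$ exceeds by ten the constant that (6.2) gives for $\varepsilon/4$ and $d$;
- $\beta=\alpha/(300d')$;
- $\tau$ is small, then $\rho$ is large, and then $\ell$ is large.

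For a matching $M_0\subseteq E$, a *monomer* is an uncovered free vertex. An edge is *exceptional* if it belongs to $M_0$, or meets a switch, or has no free end.

(2) *There is a matching $M_0\subseteq E$ with the following two properties. Every circuit of $G$ has a subpath of length $\ell$ with more than $\alpha\ell$ exceptional edges. In every connected set of at least $\ell$ vertices, the proportion of monomers is at most $\beta$.*

Let $y=(1-\tau)x$ on $E$, and $y=0$ elsewhere. Give $e\in E$ the weight $w(e)=y(e)(1-y(e))/\tau^2$, or $w(e)=y(e)/\tau$ if $e$ is an exit. Choose $M_0$ with probability proportional to the product of its weights.

On a forest, let $m(v,e)$ be the probability that $v$ is uncovered when $e$ is deleted. Then
$$m(v,e)=\Bigl(1+\sum_{f=vu\ne e}w(f)\,m(u,f)\Bigr)^{-1},$$
where $m(u,f)=1$ if $f$ is an exit. One solution is $m(v,e)=\tau/(1-y(e))$. The values lie in $[\tau^2/2,1]$, and in logarithmic coordinates the recursion contracts the supremum norm by the factor $1-\tau^2/2$.

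This solution defines an *ideal law* on the edges incident with a subtree. A free vertex that is reached along an unmatched edge $e$ uses another edge $f$ with probability $y(f)/(1-y(e))$. It is a monomer with probability at most $3\tau$.

Consider a subtree with $z\le3\ell$ vertices, and condition in any way on the edges farther than $\rho$ from it. By the contraction, each configuration on the edges incident with the subtree has probability at most $(1+\tau)^z$ times its ideal probability.

Call a path of length $\ell$ *poor* if it has at most $\alpha\ell$ exceptional edges. Let $A(e,f)$ be the resulting bound on the probability that the path with first arc $e$ and last arc $f$ is poor. Along consecutive unexceptional edges, the ideal transition probabilities are $P(e,f)+O(\tau)$. The $j$-th power of this perturbed matrix has norm at most $7(\lambda+O(\tau))^j$. Summing over the positions of the exceptional edges gives
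$$\|A\|\le(1+\tau)^{\ell+1}\sum_{i\le\alpha\ell}\binom{\ell}{i}\,O(1)^{i+1}(\lambda+O(\tau))^{\ell-2i-1}\le\lambda_1^{\ell},$$
where $\lambda_1<1$ depends only on $\lambda$.

Suppose that all subpaths of length $\ell$ of some circuit are poor. Go around the circuit repeatedly, marking such subpaths with gaps of length $4\rho$. Stop when one comes within distance $3\rho$ of an earlier one. This yields a *ring*: a sequence of $m$ paths of length $\ell$, pairwise more than $3\rho$ apart, consecutive ones joined by gaps of length $4\rho$, and the last finishing within $3\ell$ of the start of the first. By the girth, $m\ge k/(4\ell)$.

We forbid two kinds of events. The first is that all paths of a given ring with $m\ge k/(4\ell)$ are poor. By successive conditioning, its probability is at most the product of the corresponding entries of $A$. Over all rings with $m$ paths through a given vertex, these bounds sum to at most
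$$m\,2^{O(\ell)}\bigl(2^{4\rho+1}\lambda_1^\ell\bigr)^m.$$
The second is that a given subtree with $z\in[\ell,3\ell]$ vertices has more than $\beta z$ monomers. This has probability at most $3^z(3\tau)^{\beta z}$, and there are $2^{O(z)}$ such subtrees through a vertex. For these events put $m=1$.

Give each event the weight $2^m$ times its probability bound. Call two events adjacent if their supports come within distance $3\rho$. The weights of the events through any vertex sum to at most $2^{-\ell}$. So the weights of the events adjacent to a given one sum to at most $m/4$, and (2.1) applies. Every subcubic tree with at least $\ell$ vertices can be partitioned into subtrees with between $\ell$ and $3\ell$ vertices. This proves (2).

(3) *There is a matching $M_1\subseteq E$ whose monomers are pairwise more than $d'$ apart, and which differs from $M_0$ in at most $\alpha\ell/3$ edges of any path of length $\ell$.*

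Treat the monomers one at a time. While the current one is within distance $d'$ of another, move it two steps along an alternating path in $E$, without reversing. It disappears if this path reaches an exit or another monomer.

At any time, consider the original positions of all monomers together with the final positions reached so far. Form *groups* by linking positions at distance at most $2d'+2$. Each journey stays within $d'+3$ of the group of its original position, and its final position belongs to that group. A group with $m$ original positions has at most $2m$ members, so it lies in a connected set of at most $10d'm$ vertices. By (2), that set has fewer than $\ell$ vertices. Thus every journey terminates, by the girth.

Now fix a path of length $\ell$. Suppose that the groups within distance $d'+3$ of it contain $m$ original positions in all. By (2), $m\le\beta(2\ell+20d'm)$, and so $m\le4\beta\ell$. At most $2m(2d'+8)\le\alpha\ell/3$ edges of the path have changed. This proves (3).

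We remove the remaining monomers by means of a second walk on $(X,E)$. Its states are the arcs along edges of $E$. After entering a vertex along an edge outside $M_1$, it follows the edge of $M_1$ there, and stops if there is none. After entering along $e\in M_1$, it follows another edge $f$ with probability $x(f)/(1-x(e))$. It also stops on leaving $X$. This is a walk, with $\pi=1-x$ on $M_1$ and $\pi=x$ elsewhere.

Apply (6.2) to one arc leaving each monomer. We obtain a $d$-separated family of alternating paths. They end at exits, because each avoids the other monomers. Take the symmetric difference of $M_1$ with these paths. Then add the edges of value one, and alternate edges of each switch. Let the result be $M$.

Let $M'$ be as in the statement, and consider a subpath of length $\ell$ of a circuit of $(G|X_0)\backslash M'$. Each of its edges either has a free end or meets a switch. It cannot follow an $M'$-alternating path for two consecutive edges. So among any $d$ consecutive edges of it, at most six meet a switch, and at most one lies on the paths just used. Its other exceptional edges belong to $M_0-M_1$. By (3) it has at most $7(\ell/d+1)+\alpha\ell/3\le\alpha\ell$ exceptional edges. This holds for every such subpath, contrary to (2). ∎

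## 9. THE COLORING THEOREM

*Proof of* (1.2). Let $M$ be as in (8.1), and color its edges $a$. Taking the symmetric difference with a switch changes the $a$-flux of each of its two clusters by $\pm1$.

Multiply the flux of each cluster by a sign. Choose the signs to maximize the number of switches whose two changes are opposite. Those switches include at least half of the switches in every cut. Since the switches form 72 edge-disjoint spanning trees, those with opposite changes form a 36-edge-connected multigraph on the clusters.

Direct each of them from its $-1$ end to its $+1$ end. Then using a switch changes the signed fluxes exactly as reversing it changes the outdegrees. By (2.5) there is a choice of $M'$ for which every cluster but at most one has $a$-flux divisible by four.

By (8.1), the edges incident with $X_0$ and not in $M'$ form paths whose end-edges are terminal edges. Color each of these paths alternately $b$ and $c$. The fixed connectors are among them, and form a spanning tree on the clusters. Interchanging $b$ and $c$ on a fixed connector changes the parity of the number of terminal edges of color $b$ in both of its clusters. So we can make that number even in every cluster other than the exceptional one.

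Finally, color the legs of $L_4,\dots,L_7$ in the standard way. The result is a standard outer coloring that satisfies the hypothesis of (5.2). Hence $G$ is 3-edge-colorable. ∎
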